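\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On the generalized Fermat equation of signature $(3,4,2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\it Abstract}.
We prove that the Diophantine equation $x^3+y^4=z^{2n}$ has no solution in nonzero coprime integers for any $n\geq2$. Together with a theorem of Bennett, Chen, Dahmen and Yazdani, this establishes Beal's conjecture for every ordering of the exponents $3$, $4$, $2n$. The obstacle is the trivial solution $(0,1,1)$. Two Frey curves over $\QQ$ reduce the problem to a $\QQ$-curve of degree $3$ over $\QQ(\sqrt{-2})$. A dimension count shows that this curve is congruent to a form with complex multiplication. We exclude such a congruence by means of a rank zero quotient of a twisted non-split Cartan Jacobian, constructed from $24$ explicit quaternions. No new machine computation is needed.

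\section{Introduction}

Let $A$, $B$, $C$ be nonzero integers and let $p,q,r$ be exponents with $1/p+1/q+1/r<1$. An integer solution of
\begin{equation}\label{GFE}
Ax^p+By^q=Cz^r
\end{equation}
is \emph{primitive} if $\gcd(x,y,z)=1$, and \emph{non-trivial} if $xyz\neq0$. By Darmon and Granville \cite{DG}, the primitive solutions are finite in number. Beal's conjecture says that all of them are trivial when $A=B=C=1$ and $p,q,r\geq3$.

Effective proofs of Vojta's conjecture were announced this month by Alp\"oge and a collaborator, and by OpenAI (we rely on the account in \cite{Me}). They imply that Beal's conjecture has at most finitely many counterexamples. As far as we know, they give no bound within reach of a search, and we make no use of them. The problem that remains is to solve the equations completely, for all exponents.

Few infinite families have been solved in this sense. They include the signatures $(n,n,n)$, $(n,n,2)$, $(n,n,3)$, $(2,4,n)$, $(2,6,n)$, $(3,3,2n)$, $(3,6,n)$ and $(4,2n,3)$; see the surveys \cite{BCDY,RG}. The class $Ax^2+By^{2n}=Cz^3$ has received particular attention. Chen \cite{Ch} and Dahmen \cite{Da} studied $x^2+y^{2n}=z^3$. Cha\l upka, D\k{a}browski and Soydan \cite{CDS} solved $7x^2+y^{2p}=4z^3$ for the primes $11\leq p<10^9$, $p\neq13$, by a Kraus type criterion, and also for $p$ in certain residue classes. Bennett, Chen, Dahmen and Yazdani \cite{BCDY} proved that
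\begin{equation}\label{plus}
x^4+y^{2n}=z^3
\end{equation}
has no non-trivial primitive solution for $n\geq2$.

We treat the companion of \eqref{plus} in which the two even powers have opposite signs:
\begin{equation}\label{main}
x^3+y^4=z^{2n}.
\end{equation}
To our knowledge, this equation was open for all primes $n\geq13$. For $n=11$ it follows from \cite{FNS} under GRH.

\begin{theorem}\label{thm1}
For every $n\geq2$, the Diophantine equation $x^3+y^4=z^{2n}$ has no non-trivial primitive solution.
\end{theorem}

Changing the sign of $x$ covers $x^3+y^{2n}=z^4$. With the result on \eqref{plus} we obtain the following.

\begin{corollary}
Beal's conjecture holds whenever $(p,q,r)$ is a permutation of $(3,4,2n)$ with $n\geq2$.
\end{corollary}

The hardest case of \eqref{main} contains the solution $(0,1,1)$, which survives every congruence test. So no criterion of Kraus type can settle it, even for a single exponent. We use instead the next result.

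Let $p\equiv2\pmod3$ be an odd prime, so that $-48$ is not a square modulo $p$. Let $X/\QQ$ be the complete modular curve classifying triples $(E,C,\alpha)$, where $C\subset E$ is a subgroup of order $3$ and $\alpha\in\operatorname{End}(E[p])$ satisfies $\alpha^2=-48$. Thus $X$ has level $\Gamma_0(3)$ at $3$ and non-split Cartan level at $p$. It has the involution
\[
w(E,C,\alpha)=(E/C,\ E[3]/C,\ \phi\alpha\phi^{-1}),\qquad \phi:E\to E/C.
\]
Put $M=\QQ(\sqrt{-3})$ and $L=M(\sqrt{-2})$, and let $\sigma$ generate $\operatorname{Gal}(L/M)$.

\begin{theorem}\label{thm2}
Let $p\geq11$ be a prime with $p\equiv2\pmod3$. If $P\in X(L)$ is not a cusp and $P^\sigma=wP$, then $j(P)$ is integral at every prime not dividing $6$.
\end{theorem}

The strategy behind Theorem \ref{thm2} is Mazur's \cite{Ma}. It was adapted to non-split Cartan curves by Darmon and Merel \cite{DM}, and to $\QQ$-curves by Ellenberg \cite{El}. Frey $\QQ$-curves of degree $3$ were used by Bennett and Chen \cite{BC} and by Pacetti and Villagra Torcomian \cite{PV}. For $\QQ$-curves, the necessary non-vanishing of $L$-values has been obtained analytically for large $p$ and by machine for the other $p$; see \cite{El,BEN}. We obtain it from Gross points \cite{Gr}, which Parent \cite{Pa} and Bilu, Parent and Rebolledo \cite{BPR} used in the split case. The same points allow us to choose a newform whose first Fourier coefficient is a unit at a prescribed cusp.

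We do not solve the larger family $x^2+y^3=z^{2n}$, where Catalan's solution gives a Frey curve without complex multiplication. Nor do we solve $x^3+y^4=z^n$ for odd $n$, where our first factorization is not available.

\bigskip

The plan of the paper is this.

Section \ref{prel} contains the factorization and some facts on elliptic curves.

Section \ref{small} disposes of the exponents $n=2,3,5,7$.

Section \ref{modular} reduces \eqref{main}, for a prime $n=p\geq11$, to the equation $s^6+32t^6=c^p$ with $p\equiv2\pmod 3$.

Section \ref{qcurve} attaches a point of $X$ to that equation and deduces Theorem \ref{thm1} from Theorem \ref{thm2}.

Section \ref{cusps} proves Theorem \ref{thm2}. One elementary lemma is left to Appendix A.

\section{Preliminaries}\label{prel}

It is enough to prove Theorem \ref{thm1} when $n=p$ is prime. In a primitive solution, $x,y,z$ are pairwise coprime.

\begin{lemma}\label{factor}
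Let $(x,y,z)$ be a non-trivial primitive solution of \eqref{main}, where $n=p$ is an odd prime.

(a) If $x$ is odd, there are nonzero coprime integers $u,v$ of opposite parity with
\[
z^p=u(u^2+3v^2),\qquad y^2=v(3u^2+v^2).
\]

(b) If $x$ is even then, after a possible change of the sign of $z$, there are nonzero coprime integers $a,b$, with $a$ odd, such that
\begin{equation}\label{ab}
x=2ab,\qquad z^p=a^3+2b^3,\qquad y^2=a^3-2b^3.
\end{equation}
Moreover $3\mid ab$ and $\gcd(yz,6ab)=1$.
\end{lemma}

\begin{proof}
We have $(z^p+y^2)(z^p-y^2)=x^3$. If $x$ is odd, the factors are coprime odd cubes. Writing them as $(u+v)^3$ and $(u-v)^3$ gives (a).

If $x$ is even, choose the sign so that $z\equiv1\pmod4$. The factors have greatest common divisor $2$, and the first is $2$ modulo $4$. So they equal $2a^3$ and $4b^3$, which gives \eqref{ab}. If $3\nmid ab$, then $a^3\equiv\pm b^3\pmod9$, and one of $z^p$, $y^2$ is exactly divisible by $3$. This is impossible. Hence $6\mid x$, and the last assertion follows.
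\end{proof}

Let $E$ be an elliptic curve over an $\ell$-adic field, with potentially good reduction. By \cite{ST}, inertia acts on $E[m]$, for $m\geq3$ prime to $\ell$, through a finite group that does not depend on $m$. We call it the \emph{inertia group} of $E$. It is trivial exactly when $E$ has good reduction, and it embeds in the automorphism group of the good special fibre.

\begin{lemma}\label{three}
Let $E/\QQ_3$ have potentially good reduction and $v_3(\Delta)=3$. Its inertia group is non-abelian of order $12$ if $E[2]$ is wildly ramified, and cyclic of order $4$ otherwise. In both cases $E[p]$ is absolutely irreducible for $p\geq5$.
\end{lemma}

\begin{proof}
The inertia group embeds in the dicyclic group of order $12$. Its order $e$ satisfies $12\mid e\,v_3(\Delta)$, so $e=4$ or $12$. Taking $m=4$, we see that $3\mid e$ exactly when $E[2]$ is wildly ramified. A non-abelian subgroup of $\GL_2(\FF_p)$ of order prime to $p$ is absolutely irreducible. If $e=4$, a generator has eigenvalues $\pm\sqrt{-1}$. Frobenius conjugates it to its cube, and so interchanges its eigenlines.
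\end{proof}

We use modularity and level lowering \cite{BCDT,Ri} in the following form. Let $p\geq11$, and let $E/\QQ$ be semistable at each $\ell\geq5$, with $p\mid v_\ell(\Delta_{\min})$. If $E[p]$ is irreducible, it arises from a newform of weight $2$ and trivial character whose level divides the $\{2,3\}$-part of the conductor of $E$.

We write $\chi_d$ for the quadratic character of discriminant $d$.

\section{The Diophantine equation $x^3+y^4=z^{2n}$ for $n=2,3,5,7$}\label{small}

\begin{proposition}\label{smallprop}
Theorem \ref{thm1} holds for $n=2,3,5,7$. Also, \eqref{main} has no non-trivial solution with $z=\pm1$.
\end{proposition}

\begin{proof}
Let $n=2$. If $x$ is odd, then $z+y=a^3$, $z-y=b^3$ and $z^2+y^2=c^3$, so $a^6+b^6=2c^3$. Euler's theorem on $X^3+Y^3=2Z^3$ gives $a^2=b^2$, hence $yz=0$. If $x$ is even, put $z=u+v$ and $y=u-v$. Then $x^3=8uv(u^2+v^2)$, so $u$, $v$ and $u^2+v^2$ are cubes. This contradicts Fermat's theorem for cubes.

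Let $n=3$. The rational points of $Y^2=X^3+1$ have $Y\in\{0,\pm1,\pm3\}$. So a non-trivial primitive solution has $y^2=3|z|^3$, which is impossible. This also covers $z=\pm1$ for any $n$.

For $n=5$, Siksek and Stoll \cite{SS} proved that $x^3+y^4+z^5=0$ has no non-trivial primitive solution. For $n=7$, Poonen, Schaefer and Stoll \cite{PSS} proved that the primitive solutions of $X^2+Y^3=Z^7$ have $Z\in\{0,\pm1,2,17,65,113\}$. The only nonzero square in this set is $1$.
\end{proof}

\section{A modular approach to the Diophantine equation $x^3+y^4=z^{2p}$}\label{modular}

In this section and the next, $p\geq11$ is prime and $(x,y,z)$ is a non-trivial primitive solution of \eqref{main} with $n=p$.

\subsection{The case of odd $x$}

\begin{proposition}
The integer $x$ is even.
\end{proposition}

\begin{proof}
Suppose not, and take $u,v$ from Lemma \ref{factor}(a).

If $3\nmid u$, then $u=c^p$ and $u^2+3v^2=d^p$, so $d^p+(-c^2)^p=3v^2$. By Bennett and Skinner \cite[Theorem 1.1]{BS}, the equation $X^p+Y^p=3Z^2$ has no solution in nonzero pairwise coprime integers.

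If $3\mid u$, then $v$ and $3u^2+v^2$ are coprime, so both are squares. Reduction modulo $4$ shows that $u$ is even and $v\equiv1\pmod4$. Also $u=3^{p-1}c^p$ and $u^2+3v^2=3d^p$. Put $k=3^{2p-3}c^{2p}$, so that $v^2+k=d^p$. The curve
\[
Y^2+XY=X^3+\frac{v-1}{4}X^2-\frac{k}{64}X
\]
has $\Delta=2^{-12}k^2d^p$ and $c_4=v^2+3k/4$. These are coprime, so the curve is semistable, and its $p$-torsion is irreducible by \cite{Ma}. Level lowering gives a newform of weight $2$ and level dividing $6$. There is none.
\end{proof}

\subsection{The case of even $x$}

Take $a,b$ as in \eqref{ab}. We have $y^2+4b^3=z^p$ as well as $y^4+x^3=z^{2p}$. These give two Frey curves:
\begin{align*}
E_1&:\ Y^2=X^3+3bX+y, & \Delta&=-2^43^3z^p, & j&=1728\cdot4b^3/z^p,\\
E_2&:\ Y^2=X^3+6abX+2y^2, & \Delta&=-2^63^3z^{2p}, & j&=1728\,x^3/z^{2p}.
\end{align*}
Both are semistable outside $6$ and have potentially good reduction at $2$ and $3$.

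\begin{lemma}\label{five}
We have $5\nmid z$ and $a_5(E_2)\in\{0,\pm4\}$.
\end{lemma}

\begin{proof}
If $3\mid b$, then \eqref{ab} gives $y^2\equiv1\pmod9$. If $3\mid a$, it gives $b\equiv1\pmod3$ and $y^2\equiv7\pmod9$. In both cases $y^2+3b\equiv1\pmod9$ and $3\nmid y^2+b$. For $g(X)=X^3+3bX+y$ we have
\[
\tfrac19\,g(-y+3h)=\tfrac19\,y(1-y^2-3b)+(y^2+b)h-3yh^2+3h^3.
\]
By Hensel's lemma, $g$ has a root in $\ZZ_3$. Lemma \ref{three} shows that $E_1[p]$ is irreducible and tamely ramified at $3$. The conductor exponent at $2$ is at most $v_2(\Delta)=4$. So $E_1[p]$ arises from a newform of level dividing $144$.

There are six such newforms. All are quadratic twists of those of levels $24$ and $36$, so they have $a_5\in\{0,\pm2\}$. None of these values is $\pm6$ modulo $p$. Hence $5\nmid z$, and Hasse's bound gives $a_5(E_1)\in\{0,\pm2\}$.

Suppose that $5\nmid aby$. Then $y^2/z^p\not\equiv0,\pm1\pmod5$, so
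\[
j(E_1)=1728(1-y^2/z^p)\equiv2\text{ or }4\pmod5.
\]
Thus $E_1$ reduces to a quadratic twist of $Y^2=X^3+X+1$ or of $Y^2=X^3+2X+1$. These curves have $a_5=-3$ and $a_5=-1$, a contradiction.

If $5\mid ab$, the reduction of $E_2$ has $j=0$, so $a_5(E_2)=0$. If $5\mid y$, then $a\equiv3b\pmod5$. So $E_2$ reduces to $Y^2=X^3\pm2X$, and $a_5(E_2)=\pm4$.
\end{proof}

We need the following result of Freitas, Naskr\k{e}cki and Stoll \cite[\S2]{FNS}. Let $U^2+V^3=W^p\neq0$ with $U,V$ coprime, and suppose that the curve $Y^2=X^3+3VX-2U$ has irreducible $p$-torsion. Then this $p$-torsion is isomorphic to that of a quadratic twist of one of the following curves. We add their values of $|a_5|$.
\[
\begin{array}{c|ccccccc}
\text{curve}&27a1&54a1&96a1&288a1&864a1&864b1&864c1\\ \hline
|a_5|&0&3&2&4&1&2&2
\end{array}
\]

\begin{proposition}\label{beven}
The integer $b$ is even, and $p\equiv2\pmod3$.
\end{proposition}

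\begin{proof}
Put $\theta=\sqrt[3]{2}$. The cubic defining $E_2$ has the root $-a\theta+b\theta^2$, so $E_2[2]$ is wildly ramified at $3$. By Lemma \ref{three}, $E_2[p]$ is irreducible and wildly ramified at $3$. Apply the result above with $(U,V,W)=(-y^2,x,z^2)$. Lemma \ref{five} leaves only $27a1$ and $288a1$, and the latter is tame at $3$. So $E_2[p]$ is a quadratic twist of the $p$-torsion of $27a1$.

It follows that a quadratic twist of $E_2$ has good reduction at $2$. A curve over $\QQ_2$ with good reduction has $c_4$ odd or divisible by $16$, so $v_2(j)=0$ or $v_2(j)\geq12$. Since $v_2(j(E_2))=9+3v_2(b)$, the integer $b$ is even.

The curve $27a1$ has complex multiplication by $M$. If $p\equiv1\pmod3$, the Galois image on $E_2[p]$ therefore normalizes a split Cartan subgroup. For $p\geq11$, an elliptic curve over $\QQ$ with this property has complex multiplication (see \cite{BPR}, and \cite{BDMTV} for $p=13$). Then $j(E_2)$ is an integer and $z=\pm1$, contrary to Proposition \ref{smallprop}.
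\end{proof}

\subsection{Reduction to signature $(6,6,p)$}

The parametrization below is one of Zagier's families for $x^3+y^4=z^2$; see \cite{Beu}.

\begin{lemma}
There are integers $s,t,c$ with
\begin{equation}\label{st}
s^6+32t^6=c^p,\qquad \gcd(s,2t)=\gcd(c,6)=1,\qquad 3\mid st,\qquad c>1.
\end{equation}
\end{lemma}

\begin{proof}
The ring $\ZZ[\theta]$ is a principal ideal domain with units $\pm(\theta-1)^k$. In
\[
y^2=(a-b\theta)(a^2+ab\theta+b^2\theta^2)
\]
the factors are positive, and they are coprime because $\gcd(y,6ab)=1$. So $a-b\theta$ is $\eta^2$ or $(\theta-1)\eta^2$. Write $\eta=r_0+r_1\theta+r_2\theta^2$. Then $r_0$ is odd and
\[
\eta^2=(r_0^2+4r_1r_2)+2(r_0r_1+r_2^2)\theta+(r_1^2+2r_0r_2)\theta^2.
\]
The coefficient of $\theta$ in $(\theta-1)\eta^2$ is odd. As $b$ is even, $a-b\theta=\eta^2$.

Hence $r_1^2=-2r_0r_2$ and $\gcd(r_0,r_2)=1$. Up to sign, $(r_0,r_1,r_2)=(s^2,-2st,-2t^2)$ with $\gcd(s,2t)=1$. This gives
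\[
a=s(s^3+16t^3),\qquad b=4t(s^3-2t^3),
\]
so $st\neq0$ and
\[
z^p=a^3+2b^3=(s^6+32t^6)(s^6+176s^3t^3-32t^6).
\]
A prime dividing both factors is prime to $2st$. It divides their sum $2s^3(s^3+88t^3)$, and hence divides $88^2+32=6^5$. Since $\gcd(z,6)=1$, the factors are coprime, so the first is a $p$-th power. If $3\nmid st$, it would be divisible by $3$.
\end{proof}

\section{The Diophantine equation $s^6+32t^6=c^p$}\label{qcurve}

\subsection{A $\QQ$-curve of degree $3$}

Let $K=\QQ(\sqrt{-2})$, and denote its conjugation by a bar. For $s,t,c$ as in \eqref{st}, put
\[
\nu=s^3+4t^3\sqrt{-2},\qquad m=-2t\sqrt{-2}.
\]
Then $\nu\bar\nu=c^p$ and $m^3=2(\nu-\bar\nu)$. The elements $\nu$ and $\bar\nu$ are coprime, so their valuations are multiples of $p$. The curve
\[
E:\ Y^2+3mXY+2\nu Y=X^3
\]
has
\begin{gather*}
\Delta=-2^43^3\nu^3\bar\nu,\qquad c_4=18m(\nu-9\bar\nu),\\
c_6=108(\nu^2+18\nu\bar\nu-27\bar\nu^2).
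\end{gather*}
It is semistable outside $6$, with multiplicative reduction at the primes dividing $c$. As $c>1$, it has no complex multiplication.

Let $C$ be the subgroup of order $3$ generated by $(0,0)$. By V\'elu's formulas, $E/C$ has invariants $9\bar c_4$ and $-27\bar c_6$. It is therefore the twist of $\bar E$ by $-3$. Let $E'$ be the twist of $E$ by $\gamma=2+\sqrt{-2}$. Since $-3\gamma\bar\gamma=(3\sqrt{-2})^2$, there is an isogeny $\phi:E'\to\bar E'$ over $K$ with kernel $C$, and $\bar\phi\phi=\pm3$.

The sign is positive. Indeed, complex conjugation followed by $\bar\phi$ acts on $H_1(E'(\CC),\ZZ)$ with determinant $-3$. It thus has real eigenvalues, and its square is $\bar\phi\phi$.

Define a representation $\rho$ of $G_\QQ$ on $E'[p]\otimes\overline\FF_p$ by
\[
\rho(g)=g\quad(g\in G_K),\qquad \rho(g)=\frac{1}{\sqrt3}\,\bar\phi\circ g\quad(g\notin G_K).
\]
Its determinant is the cyclotomic character, so it is odd. The field $K$ and the twist by $\gamma$ are unramified outside $6$. By the theory of the Tate curve, $\rho$ is unramified outside $6p$ and finite at $p$.

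\begin{lemma}\label{local}
The restrictions of $\rho$ to the decomposition groups at $2$ and $3$ are irreducible. The group $\rho(I_3)$ is cyclic of order $4$. The group $\rho(I_2)$ is cyclic of order $6$ or $12$, and $\rho(I_2\cap G_K)$ has order $6$.
\end{lemma}

\begin{proof}
The prime $3$ splits in $K$. Over $\QQ_3$, the curve $E$ has $v_3(\Delta)=3$ and potentially good reduction. Since $3\mid st$, Hensel's lemma gives a root $r\in\ZZ_3$ of $r^3+6t^2r-s^3$: start from $r=0$ if $3\mid s$, and from $r=s$ if $3\mid t$. The number $r'=r+t\sqrt{-2}$ satisfies $2r'^3=2\nu-3mr'^2$. So $-r'^2$ is a root of the $2$-division polynomial $4X^3+(3mX+2\nu)^2$. Lemma \ref{three} now gives the assertions at $3$, which are unaffected by a quadratic twist.

At $\sqrt{-2}$ we have $v(\Delta)=8$. Adjoin $\sqrt[3]{2}$ and rescale by it. The equation stays integral and the discriminant becomes a unit. So the inertia group of $E$ has order $3$. As $\gamma$ is a uniformizer, the inertia group of $E'$ is cyclic of order $6$.

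This group has index at most $2$ in $\rho(I_2)$. Its subgroup of order $3$ is normal in $\rho(I_2)$, and so is the image of wild inertia. Hence $\rho(I_2)$ is abelian, and it is cyclic because it lies in $\SL_2$. Frobenius squares the elements of order $3$, so it interchanges their two eigenlines.
\end{proof}

By Serre's conjecture, proved by Khare and Wintenberger \cite{KW}, $\rho$ arises from a newform $f$ of weight $2$ and trivial character whose level has no prime factor other than $2$ and $3$.

\subsection{Application of a dimension count}

\begin{proposition}\label{CM}
We have $f=f\otimes\chi_{-3}$.
\end{proposition}

\begin{proof}
Let $\rho_f$ be the $p$-adic representation of $f$ lifting $\rho$, and let $\pi=\otimes\pi_\ell$ be its automorphic representation. For $\ell=2,3$, Lemma \ref{local} shows that $\rho_f$ is locally irreducible, so $\rho_f(I_\ell)$ is finite. The kernel of $\rho_f(I_\ell)\to\rho(I_\ell)$ is a $p$-group. It injects into the tame quotient, so each of its elements is conjugate to its $\ell$-th power. The eigenvalues then have order dividing $\ell^2-1$, and the kernel is trivial. Thus Lemma \ref{local} also describes $\rho_f$.

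We now use the description of supercuspidal representations by admissible pairs \cite[\S\S19, 34]{BH}. At $3$, the representation $\pi_3$ has level zero. It contains the two-dimensional cuspidal representation $\tau_3$ of $\PGL_2(\FF_3)\cong S_4$. We have $\tau_3\otimes(\chi_{-3}\circ\det)\cong\tau_3$. The eigenvalues of a non-trivial unipotent element on $\tau_3$ are the two primitive cube roots of unity.

At $2$, the representation $\rho_f$ is induced from a character $\xi$ of the unramified quadratic extension of $\QQ_2$. If $\xi'$ is its conjugate, then $\xi/\xi'=\xi^2$ on the units. The least level of a twist of $\pi_2$ is the level of $\xi/\xi'$.

If $\rho(I_2)$ has order $6$, this level is $0$. Then $\pi_2$ contains a representation $\tau_2$ of $\GL_2(\ZZ_2)$ of dimension $1$.

If $\rho(I_2)$ has order $12$, then $\xi^6$ cuts out the inertia group of $K$, and $\xi^4$ is tame. So $\xi/\xi'=\chi_{-8}\circ\operatorname{Norm}$ on the principal units. This character has conductor $2^3$, that is, level $2$. By \cite[\S19.4]{BH}, $\pi_2$ then contains an irreducible representation $\tau_2$ of $\GL_2(\ZZ_2)$ of dimension $4$. It is induced from the subgroup of index $2$ lying over $\FF_4^\times\subset\GL_2(\FF_2)$.

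Both $\pi$ and $\pi\otimes\chi_{-3}$ contain the representation $\tau_2\otimes\tau_3$ of $\GL_2(\widehat\ZZ)$. Let $W$ be its dual. By the Eichler--Shimura isomorphism, each newform of weight $2$ containing $\tau_2\otimes\tau_3$ contributes at least $2$ to $h=\dim H^1(\PSL_2(\ZZ),W)$. So it suffices to prove $h\leq3$.

The group $\PSL_2(\ZZ)$ is the free product of the groups generated by
\[
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\quad\text{and}\quad R=\begin{pmatrix}0&-1\\1&-1\end{pmatrix}.
\]
It has no invariants in $W$, since $\SL_2(\FF_3)$ has none in $\tau_3$. Hence
\[
h=\dim W-\dim W^S-\dim W^R.
\]
If $\dim\tau_2=1$, then $h\leq2$. Suppose that $\dim\tau_2=4$. The matrix $S$ lies outside the inducing subgroup, so its trace on $W$ is zero and $\dim W^S=4$. If $R$ acted trivially on $\tau_2$, then $\tau_2$ would factor through the determinant and the sign character of $\GL_2(\FF_2)$. This is impossible for an irreducible representation of dimension $4$. So $R$ has a primitive cube root of unity as an eigenvalue on $\tau_2$. It is a non-trivial unipotent modulo $3$, so $W^R\neq0$. Therefore $h\leq8-4-1=3$.
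\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

By Proposition \ref{CM} there is an invertible endomorphism $\alpha$ with
\[
\rho(g)\alpha\rho(g)^{-1}=\chi_{-3}(g)\alpha\qquad(g\in G_\QQ).
\]
It has trace zero and is unique up to a scalar. The conjugation action is defined over $\FF_p$, so we may take $\alpha\in\operatorname{End}(E'[p])$.

Since $\chi_{-3}$ is unramified at $2$, the map $\alpha$ commutes with an element of order $3$ in $\rho(I_2\cap G_K)$. By Proposition \ref{beven} we have $p\equiv2\pmod3$, so this element generates a field $\FF_{p^2}$ in $\operatorname{End}(E'[p])$. That field contains $\alpha$. Thus $\alpha^2$ is a non-square scalar, and we may rescale so that $\alpha^2=-48$.

The triple $P=(E',C,\alpha)$ is a point of $X(L)$. Let $g\in G_M$ lift $\sigma$. Then $\bar\phi\circ g$ commutes with $\alpha$, so
\[
g\alpha g^{-1}=\bar\phi^{-1}\alpha\bar\phi=\phi\alpha\phi^{-1}.
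\]
Also $\bar C=\ker\bar\phi=\phi(E'[3])$. Hence $P^\sigma=wP$. But $j(P)$ is not integral at the primes dividing $c$, where $c>1$ is prime to $6$. This contradicts Theorem \ref{thm2}. Together with Proposition \ref{smallprop}, it proves Theorem \ref{thm1}. \qed

\section{Points on the twisted modular curve}\label{cusps}

We now prove Theorem \ref{thm2}. Throughout, $p\geq11$ and $p\equiv2\pmod3$. Put $G=\GL_2(\FF_p)$ and
\[
\cH=\{\beta\in M_2(\FF_p):\beta^2=-48\}.
\]
This is a single conjugacy class, whose centralizers are the non-split Cartan subgroups. A \emph{horocycle} is an orbit in $\cH$ of a subgroup of $G$ of order $p$. It has $p$ elements. A non-split Cartan subgroup permutes the $p+1$ subgroups of order $p$ transitively, so $G$ acts transitively on the horocycles.

\subsection{Twenty-four quaternions}

Let $D$ be the quaternion algebra over $\QQ$ with $i^2=-3$, $j^2=-1$ and $ij=-ji$. It is ramified at $3$ and $\infty$. With $\varrho=(-1+i)/2$, the order $\cO=\ZZ[\varrho]+\ZZ[\varrho]j$ is maximal. It has class number one and $12$ units. Its normalizer modulo $\QQ^\times$ is the group $\Gamma$ of order $12$ generated by $\varrho$, $i$ and $j$. Put
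\[
\cB=\{\beta\in\cO\setminus2\cO:\ \beta^2=-48\}.
\]

Write $\beta=ki+mj$ with $k\in\ZZ$ and $m\in\ZZ[\varrho]$. Then $3k^2+m\bar m=48$. If $k$ is even, then $\beta\in2\cO$. Since $45$ is not a norm from $\ZZ[\varrho]$, we find that
\[
\cB=\{\pm3i+mj:\ m\bar m=21\},
\]
a set of $24$ elements. Conjugation by $\varrho$, $i$, $j$ sends $(k,m)$ to $(k,\varrho^2m)$, $(k,-m)$, $(-k,\bar m)$ respectively. So $\Gamma$ acts freely on $\cB$, with two orbits $\cB^+$ and $\cB^-=-\cB^+$. The group $\cO^\times$ has four orbits.

Fix an isomorphism $\cO/p\cO\cong M_2(\FF_p)$. The difference of two values of $m$ has norm at most $84<p^2$. Hence reduction embeds $\cB$ in $\cH$. For a function $\Phi$ on $\cH$ put
\[
\mu(\Phi)=\sum_{\beta\in\cB^+}\Phi(\beta)-\sum_{\beta\in\cB^-}\Phi(\beta).
\]

\begin{lemma}\label{horo}
Some horocycle contains exactly one or exactly two points of $\cB$.
\end{lemma}

The proof is in Appendix A.

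\subsection{Application of Waldspurger's formula}

Every element of $\PGL_2(\FF_p)$ is conjugate to its inverse, so all complex representations of this group are self-dual.

\begin{proposition}\label{nonvan}
Let $V$ be an irreducible complex representation of $\PGL_2(\FF_p)$ with $\dim V>1$. Suppose that $\mu(\Phi)\neq0$ for some function $\Phi$ on $\cH$ in the $V$-isotypic component. Then there is a newform $f$ of weight $2$ and trivial character, with automorphic representation $\pi$, such that
\begin{enumerate}
\item[(1)] $\pi$ is unramified outside $3p$, and $\pi_3$ is the untwisted Steinberg representation;
\item[(2)] the restriction of $\pi_p$ to $\GL_2(\ZZ_p)$ contains $V$;
\item[(3)] $L(f\otimes\chi_{-8},1)\,L(f\otimes\chi_{24},1)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functional $\mu$ is $\Gamma$-invariant. After averaging, we may assume that $\Phi$ is $\Gamma$-invariant too. Fix $\beta_0\in\cB^+$. Then $\Phi(\beta_0)\neq\Phi(-\beta_0)$.

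Hats denote finite adelizations. The normalizer of $\widehat\cO$ is $\mathcal N=\widehat\QQ^\times D_3^\times\widehat\cO^\times$, and $\widehat D^\times=D^\times\widehat\cO^\times$. So the formula
\[
\varphi(\delta k)=\Phi(k_p\beta_0k_p^{-1})\qquad(\delta\in D^\times,\ k\in\mathcal N)
\]
defines an automorphic form on $D^\times$ that is trivial at infinity. It is invariant under the centre, under $D_3^\times$, and under $\cO_r^\times$ for all primes $r\neq p$. Its translates under $\cO_p^\times$ span a $V$-isotypic space.

Identify $M$ with $\QQ(\beta_0)$. The order $\mathcal R=M\cap\cO=\ZZ[\beta_0]$ has conductor $8$ and class number $4$. For $\mathfrak t\in\widehat M^\times$ write $\mathfrak t=\delta k$ with $k\in\widehat\cO^\times$. Then
\[
\beta_{\mathfrak t}=k\beta_0k^{-1}=\delta^{-1}\beta_0\delta
\]
lies in $\cB$, and $\varphi(\mathfrak t)=\Phi(\beta_{\mathfrak t})$. We get a map from $\Pic\mathcal R=M^\times\backslash\widehat M^\times/\widehat{\mathcal R}^\times$ to the set of $\cO^\times$-orbits in $\cB$. It is injective: if $\delta k$ and $\delta'k'$ give the same element of $\cB$, then $\delta'\delta^{-1}\in M^\times$ and $k^{-1}k'\in\widehat{\mathcal R}^\times$. Both sets have four elements, so the map is bijective. Therefore $\varphi$ is not constant on $\Pic\mathcal R$.

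Let $\mathfrak p\in\Pic\mathcal R$ be the class of the prime above $3$. It has order $2$, since $X^2+48Y^2$ does not represent $3$. Invariance under $D_3^\times$ shows that $\varphi$ factors through $\Pic\mathcal R/\langle\mathfrak p\rangle$, a group of order $2$. The character $\chi=\chi_{-8}\circ\operatorname{Norm}$ is a non-trivial character of $\Pic\mathcal R$, and $\chi(\mathfrak p)=\chi_{-8}(3)=1$. Consequently
\[
\sum_{\mathfrak t\in\Pic\mathcal R}\chi(\mathfrak t)\varphi(\mathfrak t)\neq0.
\]

So the component of $\varphi$ in some irreducible automorphic representation has a nonzero toric period against $\chi$. That representation contains $V$, so it is not a character. Let $\pi$ be its Jacquet--Langlands transfer. Properties (1) and (2) follow from the invariance properties of $\varphi$. By Waldspurger's theorem \cite{Wa}, a nonzero toric period implies $L(\frac12,\pi_M\otimes\chi)\neq0$. This is (3).
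\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Suppose that $j(P)$ is not integral at a prime of $L$ above $\ell>3$. Let $F$ be the completion there. It is unramified of degree at most $2$ over $\QQ_\ell$. We identify $\overline\QQ_\ell$ with $\CC$. Coefficients are taken in a sufficiently large finite extension of $F$, and congruences are modulo its maximal ideal.

\medskip
(i) {\it The position of $P$.}
Over $F$, the point $P$ is represented by a Tate curve with parameter $q$, together with $C$ and $\alpha$. The group $G_F$ acts on the line $\mu_p$ by the cyclotomic character. It acts in the same way on $\alpha\mu_p$, which is a different line. The determinant is also the cyclotomic character, so $G_F$ acts trivially on the $p$-torsion. Hence $F$ contains a primitive $p$-th root of unity $\zeta$ and a root $u_0=q^{1/p}$. In particular
\[
v_\ell(u_0)\geq1,\qquad \ell\equiv\pm1\pmod p.
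\]
It follows that $\ell\geq2p-1$, so $\ell\nmid\#G$. The point $wP$ satisfies the same hypotheses as $P$. Interchanging them if necessary, we may assume that $C=\mu_3$.

Let $\widetilde X$ be the complete modular curve classifying $(E,C)$ together with a basis of $E[p]$. It is smooth over $\ZZ[1/3p]$ and has an action of $G$; see \cite{KM}. The diagonal matrices permute its geometric components transitively. The Tate curve with parameter $u^p$, subgroup $\mu_3$ and basis $(\zeta,u)$ defines a cusp $\infty$, with local parameter $u$.

Let $\alpha_0\in\cH$ be the matrix of $\alpha$ in the basis $(\zeta,u_0)$, and let $T$ be its centralizer. Then $X=\widetilde X/T$, and $P$ is the image of the point $u=u_0$.

Write the expansion of a regular differential at $\infty$ as
\[
\omega=\sum_{n\geq1}a_n(\omega)u^n\,\frac{du}u.
\]
The unipotent subgroup $N$ that fixes $\infty$ acts by the substitutions $u\mapsto\zeta^ku$. So $a_1$ transforms under a non-trivial character $\psi$ of $N$. Put
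\[
e_\psi=\frac1p\sum_{g\in N}\psi(g)^{-1}g,\qquad e_T=\frac1{\#T}\sum_{g\in T}g.
\]
Then $a_1=a_1\circ e_\psi$. As $\ell\nmid\#G$, these idempotents and the central idempotents of $G$ are integral. For the same reason, every irreducible representation $V$ of $G$ has an irreducible reduction $\overline V$.

\medskip
(ii) {\it The choice of a newform.}
Let $\Phi_0$ be the characteristic function of the point $\alpha_0\in\cH$. The function $pe_\psi\Phi_0$ is supported on a horocycle, where it takes each $p$-th root of unity once. Choose $g\in G$ carrying this horocycle to the one in Lemma \ref{horo}. Then $p\,\mu(ge_\psi\Phi_0)$ has the form $\pm\zeta^a$ or $\pm\zeta^a\pm\zeta^b$ with $a\not\equiv b\pmod p$. Each of these is a unit at $\ell$.

Decompose $\Phi_0=\sum_V\Phi_V$ into isotypic components. They are integral and $T$-invariant. For at least one $V$, the number $\mu(ge_\psi\Phi_V)$ is a unit. For this $V$,
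\begin{equation}\label{good}
e_\psi e_T\overline V\neq0.
\end{equation}
In particular $N$ acts non-trivially, so $\dim V>1$. Let $f$ be the newform given by Proposition \ref{nonvan}, applied to $ge_\psi\Phi_V$.

\medskip
(iii) {\it A differential with unit first coefficient.}
By (1) and (2), the $f$-eigenspace of regular differentials on $\widetilde X$ contains a copy of $V$. Let $\Lambda$ be the lattice of integral differentials in this copy. Its reduction $\overline V$ embeds in the differentials on the special fibre. The Hecke relations give
\begin{equation}\label{hecke}
a_n(\omega)=a_n(f)\,a_1(d_n\omega)\qquad(\omega\in\Lambda,\ p\nmid n),
\end{equation}
where $d_n\in G$ is a diagonal matrix.

We claim that $a_1$ is nonzero on $\overline V$. If not, \eqref{hecke} gives $a_n\equiv0$ on $\Lambda$ whenever $p\nmid n$. Take $\omega\in e_\psi\Lambda$. Every diagonal translate of $\omega$ transforms under a non-trivial character of $N$, so its coefficients with $p\mid n$ vanish. Thus all these translates have expansion $\equiv0$. This means that $\omega$ has expansion $\equiv0$ at a cusp of every component, so $\omega\equiv0$. Hence $e_\psi\overline V=0$, contrary to \eqref{good}.

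By uniqueness of Whittaker models for $G$, the space $e_\psi\overline V$ is a line. The claim shows that $a_1$ is injective on it. So by \eqref{good} there is an $\omega\in e_T\Lambda$ for which $a_1(\omega)$ is a unit. Being $T$-invariant, $\omega$ descends to $X$. Finally $w^*\omega=-\omega$, because the Atkin--Lehner element acts by $-1$ on the Iwahori-fixed line of the Steinberg representation.

\medskip
(iv) {\it The contradiction.}
Let $B$ be the $f$-isotypic quotient of the Jacobian of $X$. By the Eichler--Shimura relation and the isogeny theorem, $B$ is isogenous over $\QQ$ to a power of the abelian variety $A_f$. By (3) and the theorem of Kolyvagin and Logachev \cite{KL}, the twists of $A_f$ by $\chi_{-8}$ and $\chi_{24}$ have finitely many rational points. These are the two characters of $\operatorname{Gal}(L/\QQ)$ that are non-trivial on $\sigma$. So every point of $B(L)$ negated by $\sigma$ is torsion. This applies to the image of the divisor $(P)-(wP)$.

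Consider the $\ell$-adic abelian integral of $\omega$. It factors through $B$ and vanishes on torsion. The class of $(\infty)-(w\infty)$ is torsion by the Manin--Drinfeld theorem. Using $w^*\omega=-\omega$, we get
\[
0=\int_{wP}^P\omega=\int_{wP}^{w\infty}\omega+\int_{w\infty}^{\infty}\omega+\int_\infty^P\omega
=2\int_\infty^P\omega=2\sum_{n\geq1}\frac{a_n(\omega)}n\,u_0^n.
\]
The first term of the sum has valuation $v_\ell(u_0)$. Every other term has larger valuation, since $v_\ell(u_0)\geq1$ and $\ell>2$. So the sum is nonzero, a contradiction. \qed

\section*{Appendix A. Proof of Lemma \ref{horo}}

The subgroups of $G$ of order $p$ are the groups $1+\FF_p\epsilon$, where $\epsilon\neq0$ is nilpotent. The orbits of such a group on $\cH$ are the non-empty level sets of $\beta\mapsto\tr(\beta\epsilon)$. To see this, take $\epsilon=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Then $\tr(\beta\epsilon)$ is the lower left entry of $\beta$, which is nonzero. Conjugation shifts the upper left entry by its multiples, and these two entries determine $\beta$.

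Up to scalars, the nilpotent elements form a smooth conic with $p+1$ points in the projective plane of trace zero matrices. For $\beta\neq\beta'$, the equation $\tr((\beta-\beta')\epsilon)=0$ defines a line, which meets the conic in at most two points.

Fix $\beta_0\in\cB$. If the lemma fails, each of the $p+1$ horocycles through $\beta_0$ contains at least two of the other $23$ points of $\cB$. Each of those points lies on at most two of these horocycles. Hence $2(p+1)\leq46$, which leaves only $p=11$ and $p=17$.

The elements of $\cB$ are
\[
\beta=\pm3i+\frac{3a+bi}2\,j,\qquad (|a|,|b|)\in\{(3,1),(2,4),(1,5)\}.
\]
Let $\epsilon=i+(r+si)j$. Then $\epsilon^2=-(3+r^2+3s^2)$ and
\[
-\tfrac13\tr(\beta\epsilon)=\pm6+ar+bs.
\]
We take the horocycle on which $-\frac13\tr(\beta\epsilon)=2$. Its points in $\cB$ correspond to the pairs $(a,b)$ with $ar+bs\equiv-4$ or $8\pmod p$.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
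\hline
$p$ & $(r,s)$ & $\epsilon^2$ & the twelve values of $ar+bs$ modulo $p$ & points\\
\hline
$11$ & $(4,1)$ & $-22$ & $0,\ 0,\ \pm1,\ \pm1,\ \pm2,\ \pm2,\ \pm4$ & $1$\\
$17$ & $(6,2)$ & $-51$ & $\pm1,\ \pm1,\ \pm3,\ \pm3,\ \pm4,\ \pm4$ & $2$\\
\hline
\end{tabular}
\end{center}
In both cases $\epsilon$ is nilpotent modulo $p$, and the horocycle has the required property. \qed

\end{document}
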